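\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\renewcommand{\arraystretch}{1.4}
\def\R{\mathbb{R}}
\def\inte{\operatorname{int}}
\def\range{\operatorname{range}}
\def\rec{\operatorname{rec}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title[The Optimal Complexity of Status Determination]{\bf The Optimal Complexity of Status Determination for Convex Optimization Problems in Domain-Driven Form}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine how many evaluations of a $\vartheta$-self-concordant barrier are needed to certify strict feasibility or infeasibility of a convex optimization problem in Domain-Driven form. In terms of a signed measure $\omega$ of feasibility, we obtain exact certificates in $O(\sqrt\vartheta\ln(2/|\omega|))$ Newton steps, which sharpens the bounds of Karimi and Tun\c{c}el. Our main result is a matching lower bound. It applies to every algorithm with local access to the barrier and its Legendre-Fenchel conjugate, including derivatives of all orders, and it holds in dimension $O(\sqrt\vartheta\ln\vartheta)$. In higher dimensions it also covers randomized and parallel algorithms. The same construction gives optimal lower bounds for detecting unboundedness, and shows that the classical $O(\sqrt\vartheta\ln(\vartheta/\epsilon))$ bound of interior-point methods is optimal for general barriers.
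\end{abstract}
\maketitle

\section{Introduction}
A convex optimization problem is in \emph{Domain-Driven} form \cite{KT-alg} when it is written as
\begin{equation}\label{P}
(P)\qquad \inf_x\{\ip{c}{x}: Ax\in D\},
\end{equation}
where $A:\R^n\to\R^m$ is linear and $D$ is the closure of the domain of a $\vartheta$-\emph{self-concordant (s.c.) barrier} $\Phi$. An algorithm for $(P)$ has to find out whether the instance is solvable, infeasible or unbounded, and to support its answer with a certificate. Karimi and Tun\c{c}el \cite{KT} classified these \emph{statuses} and bounded the number of iterations that an infeasible-start path-following method needs to certify them. Each of their bounds is $\sqrt\vartheta$ times the logarithm of a quantity that depends on the status.

Two questions remain. The first is what belongs inside the logarithm. The second is whether some other method, not necessarily one that follows a path, can improve on the factor $\sqrt\vartheta$ or on its product with the logarithm. In the Domain-Driven setup, the set $D$ is known through routines that evaluate $\Phi$ and its conjugate. Both questions therefore have a precise meaning: we ask for the least number of calls to these routines.

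\subsection{Contributions of this paper}
We attach to each instance a number $\omega\in[-1,1]$, which is positive exactly when $(P)$ is strictly feasible and negative exactly when $(P)$ is strictly infeasible. For all $\vartheta$ above an absolute constant and all $\rho$ below one, we prove that the worst-case number of calls needed to determine the status of the instances with $|\omega|\ge\rho$ is
\[
\Theta\left(\sqrt\vartheta\,\ln(1/\rho)\right).
\]
Table \ref{tbl} lists our bounds next to those of \cite{KT}.

\begin{table}[h]
\centering\small
\caption{Numbers of calls, up to constants and divided by $\sqrt\vartheta$. The parameters are defined in Sections \ref{sec:def} and \ref{sec:upper}.}\label{tbl}
\begin{tabular}{|p{4.3cm}|c|c|c|}
\hline
{\bf Output} & {\bf Bound in \cite{KT}} & {\bf Theorem \ref{thm:upper}} & {\bf Lower bound}\\ \hline
Exact certificate of strict infeasibility & $\ln(t_pB_p)$ & $\ln\frac2{|\omega|}$ & $\ln\frac1{|\omega|}$\\ \hline
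Strictly feasible primal-dual pair & --- & $\ln\frac2{\sigma_f}$ & ---\\ \hline
Accuracy $\epsilon$ under strict primal-dual feasibility & $\ln\frac{\vartheta}{\sigma_f\epsilon}$ & --- & $\ln\frac\vartheta\epsilon$\\ \hline
Feasible point of value at most $-1/\epsilon$ & $\ln\left(\frac{t_d}{\vartheta\epsilon}+t_dB_d\right)$ & $\ln\left(\frac2\omega\left(1+\frac{t_d}{\vartheta\epsilon}\right)\right)$ & $\ln\frac1{\vartheta\epsilon}$\\ \hline
\end{tabular}
\end{table}

After a review and some preliminaries, the article proceeds by:
\begin{itemize}
\item Designing detectors that return exact certificates without using the conjugate barrier. The unboundedness detector needs only strong unboundedness, whereas \cite{KT}-Proposition 7.2 assumes strict unboundedness (Section \ref{sec:upper}).
\item Turning a convex function that is smoothed at all scales into a s.c.\ barrier. The parameter of this barrier depends on the cost of one scale and not on the number of scales (Section \ref{sec:barrier}).
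\item Constructing hard instances whose dimension does not depend on the accuracy (Section \ref{sec:hard}).
\item Proving the lower bounds, which are the main result of the paper (Theorem \ref{thm:lower} in Section \ref{sec:lower}).
\end{itemize}

\subsection{Notations and assumptions}
We assume that $A$ is injective, that $D$ contains no line, and that a point $z^0\in\inte D$ is given. We put $y^0:=\Phi'(z^0)$. The Legendre-Fenchel (LF) conjugate $\Phi_*$ of $\Phi$ has domain $\inte D_*$, where $D_*$ is the polar of the recession cone $\rec(D)$. The support function of $D$ is $\delta_*(\cdot|D)$, the dual of a cone $K$ is $K^*$, and $\|\cdot\|$ is the Euclidean norm. We write $a\lesssim b$ if $a\le Cb$ for an absolute constant $C$, and $a\asymp b$ if also $b\lesssim a$. Variables used as subscripts denote partial derivatives.

\section{Review of upper and lower complexity bounds}
For conic problems, iteration bounds of the form $O(\sqrt\vartheta\ln(\vartheta\,\mathcal C))$, with $\mathcal C$ a condition measure, go back to Renegar \cite{Ren} and to Nesterov, Todd and Ye \cite{NTY}. The results of \cite{KT} extend those of \cite{NTY} to the Domain-Driven form. Belloni and Freund \cite{BF} proved such a bound for homogeneous conic systems by means of a normalized auxiliary problem. Section \ref{sec:upper} uses essentially their auxiliary problem. We add one barrier term, which removes $\vartheta$ from the logarithm. Recent path-following schemes for feasibility problems and for infeasible starts are given in \cite{DN,Nes26}. For problems with special structure, one can do better than the standard barrier's bound \cite{LS,Vladu}.

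The lower bounds known to us restrict the algorithm. Todd and Ye \cite{TY}, Deza, Nematollahi and Terlaky \cite{DNT}, and Mut and Terlaky \cite{MT} treat particular classes of interior-point methods for linear programming; the last paper reaches every exponent below $1/2$ for a predictor-corrector method. Nesterov and Todd \cite{NT} showed that following the primal-dual central path is optimal, up to a constant, among primal-dual methods that take short steps in the barrier metric. The papers \cite{AGV,ZLY} rule out strong polynomiality of path-following methods with general barriers. We are not aware of an earlier bound of order $\sqrt\vartheta\ln(1/\epsilon)$ that holds for all algorithms.

Our proof borrows several ideas from information-based complexity. These are the resisting oracle of Nemirovski and Yudin \cite{NY}, Nesterov's chain with a geometrically decaying minimizer \cite{Nes18}, and chains that resist higher derivatives \cite{ASS,CDHS}. Links that are flat near zero, their splitting into odd and even ones, and the use of random directions come from the work of Woodworth and Srebro on proximal oracles \cite{WS}. Repeating a hard instance at successive scales is also a known device \cite{NY,Bai}. The difficulty specific to our setting is to keep the barrier parameter bounded while the chain becomes arbitrarily long.

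\section{Some definitions and results about barriers and statuses}\label{sec:def}
A s.c.\ function $f$ is convex, satisfies $|D^3f[h,h,h]|\le2D^2f[h,h]^{3/2}$ on an open domain, and tends to $+\infty$ at the boundary. It is a $\vartheta$-s.c.\ barrier if also $Df[h]^2\le\vartheta D^2f[h,h]$. We use the following facts from \cite{NN}, for functions with positive definite Hessians.
\begin{enumerate}[(F1)]
\item The LF conjugate $f_*$ of a s.c.\ function $f$ is s.c., and $f'$ and $f_*'$ are mutually inverse diffeomorphisms between the domains. The function $f$ is a $\vartheta$-s.c.\ barrier if and only if $f_*''(y)[y,y]\le\vartheta$ for all $y$.
\item The open unit ball of the local norm at a point lies in the domain. A Newton step takes a Newton decrement $r<1$ to at most $r^2/(1-r)^2$.
\item $\ip{\Phi'(z)}{z'-z}\le\vartheta$ for $z\in\inte D$ and $z'\in D$.
\item (\cite{NN}-Proposition 5.1.4) $F(z,\tau):=400(\Phi(z/\tau)-2\vartheta\ln\tau)$ is a $\nu$-logarithmically homogeneous ($\nu$-LH) s.c.\ barrier, with $\nu:=800\vartheta$, for the closed cone $K$ generated by $D\times\{1\}$. Every $\nu$-LH s.c.\ barrier for a cone $K$ satisfies $-\ip{F'(u)}{u}=F''(u)[u,u]=\nu$, and its conjugate has domain $-\inte K^*$.
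\end{enumerate}

Following \cite{KT}, $(P)$ is \emph{strictly feasible} if $Ax\in\inte D$ for some $x$. It is \emph{strictly primal-dual feasible} if in addition $A^\top y=-c$ for some $y\in\inte D_*$. It is \emph{strictly infeasible} if some $y\in\inte D_*$ has $A^\top y=0$ and $\delta_*(y|D)<0$. It is \emph{strongly unbounded} if it is strictly feasible and some $h$ has $Ah\in\rec(D)$ and $\ip ch<0$, and \emph{strictly unbounded} if moreover $Ah\in\inte\rec(D)$.

With $K$ and $F$ as in (F4), we set
\begin{equation}\label{hom}
L:=\range(A)\times\R,\qquad u^0:=(z^0,1),\qquad \pi^0:=-\frac{F'(u^0)}\nu=\left(-\frac{y^0}{2\vartheta},\,1+\frac{\ip{y^0}{z^0}}{2\vartheta}\right).
\end{equation}
We have $K^*=\{(-y,r):\delta_*(y|D)\le r\}$. So $(P)$ is strictly feasible if and only if $L$ meets $\inte K$, and strictly infeasible if and only if $L^\perp$ meets $\inte K^*$.

The bounds of \cite{KT} involve
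\begin{align*}
t_p&:=\sup\{t\ge1: Ax+z^0/t\in D\text{ for some }x\},\\
t_d&:=\sup\{t\ge1: A^\top y=A^\top y^0-(t-1)c\text{ for some }y\in D_*\}.
\end{align*}
They also involve the supremum $B_p$ of $\|x\|$ over the solutions of the first system with $t\in(\underline t,t_p)$, for a constant $\underline t<1/2$, and a similar bound $B_d$ for the second system. Under strict primal-dual feasibility, let $\bar x$ minimize $\Phi(Ax)+\ip cx$, and put $\bar u:=(A\bar x,1)$ and $\bar\pi:=-F'(\bar u)/\nu$. The feasibility measure of \cite{KT}, with their constant $\xi$ equal to $2$, is
\begin{equation}\label{sigma}
\sigma_f:=\sup\{\alpha<1:\ \bar u-\alpha u^0\in K,\ \ \bar\pi-\alpha\pi^0\in K^*\}.
\end{equation}

\begin{definition}\label{def:oracle}
An \emph{algorithm} is given $A,c,z^0,\vartheta$ and learns about $\Phi$ only through \emph{queries}. A query names a point and one of the functions $\Phi$ and $\Phi_*$. The answer is ``outside'' if the point is not in the domain. Otherwise it is the germ of the function at the point, which includes the value and all derivatives. Computation between queries is free. A \emph{round} is a nonempty set of queries asked simultaneously.
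\end{definition}

\section{Strict detectors}\label{sec:upper}
For the next two lemmas, let $K$ be any pointed closed convex cone with a $\nu$-LH s.c.\ barrier $F$, let $L$ be any subspace, let $u^0\in\inte K$, and put $\pi^0:=-F'(u^0)/\nu$. Define
\begin{equation}\label{omega}
\omega:=\max\{\alpha\le1:\ u\in K,\ \ u+\alpha u^0\in L,\ \ \ip{\pi^0}u=1\}.
\end{equation}
The pair $(u^0,-1)$ is feasible, so $|\omega|\le1$. If $u^0\in L$, then $\omega=1$; otherwise the feasible set is compact. The measure $\omega$ of $(P)$ is the one given by the data \eqref{hom}.

\begin{lemma}\label{lem:omega}
Let $a>0$. If $\bar u\in L$ and $\bar u-au^0\in K$, then $\omega\ge a/\ip{\pi^0}{\bar u}$. If $\bar\pi\in L^\perp$ and $\bar\pi-a\pi^0\in K^*$, then $\omega\le-a/\ip{\bar\pi}{u^0}$.
\end{lemma}
\begin{proof}
In the first case $\ip{\pi^0}{\bar u}\ge a$, with equality only if $\bar u=au^0$, and then $\omega=1$. Otherwise, normalizing $\bar u-au^0$ and using convexity gives $\omega\ge\min\{1,a/(\ip{\pi^0}{\bar u}-a)\}$. In the second case, every feasible pair satisfies $0=\ip{\bar\pi}{u+\alpha u^0}\ge a+\alpha\ip{\bar\pi}{u^0}$.
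\end{proof}

\begin{lemma}\label{lem:alg}
For $\epsilon\in[0,1]$, within $O\big(\sqrt\nu\ln(2/\max\{|\omega|,\epsilon\})\big)$ Newton steps we can find a point of $L\cap\inte K$, or find a point of $L^\perp\cap\inte K^*$, or prove that $|\omega|\le\epsilon$.
\end{lemma}
\begin{proof}
If $u^0\in L$, return $u^0$. Otherwise consider
\[
F(u)-\nu\ln(1-\alpha)-t\alpha
\]
on the affine space defined by the last two constraints of \eqref{omega}. The first two terms form a $2\nu$-s.c.\ barrier. For $t=\nu/2$, the gradient at $(u^0,-1)$ is $(-\nu\pi^0,0)$, so this point is the minimizer. Starting there, we repeatedly multiply $t$ by $1+1/(8\sqrt{2\nu})$ and take a Newton step. By induction and (F2), the decrement is at most $\frac19\cdot\frac98+\frac18=\frac14$ before each step and at most $\frac19$ after it.

Let $(\dot u,\dot\alpha)$ be the Newton direction at $(u,\alpha)$, and put
\[
\hat\pi:=-F'(u)-F''(u)\dot u,\qquad g:=\frac\nu{1-\alpha}\left(1+\frac{\dot\alpha}{1-\alpha}\right).
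\]
Then $\ip{\hat\pi}u\le2\nu$ by (F4), and $\hat\pi\in\inte K^*$ by (F2) applied to $F_*$. The Newton system provides $\pi\in L^\perp$ and $b\in\R$ with $\hat\pi=\pi+b\pi^0$ and $\ip\pi{u^0}=t-g$. If $\alpha\ge0$, return $u+\alpha u^0$. If $b\le0$, return $\pi=\hat\pi-b\pi^0$.

Suppose that $\alpha<0<b$ and $t\ge4\nu$. Then $g\le2\nu\le t/2$. Every feasible pair $(u',\alpha')$ satisfies $0\le\ip{\hat\pi}{u'}=b-\alpha'(t-g)$. Hence both $0$ and $\omega$ lie in the interval $[\alpha,b/(t-g)]$, whose length is $\ip{\hat\pi}u/(t-g)\le4\nu/t$. This proves $|\omega|\le4\nu/t$. So the method stops at the latest when $t$ exceeds $4\nu/\max\{|\omega|,\epsilon\}$.
\end{proof}

\begin{theorem}\label{thm:upper}
The following hold, where each iteration evaluates $\Phi'$ and $\Phi''$ at one point.
\begin{enumerate}[(a)]
\item $(P)$ is strictly feasible if and only if $\omega>0$, and strictly infeasible if and only if $\omega<0$. For every instance and every $\epsilon\in[0,1]$, within
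\[
O\left(\sqrt\vartheta\ln\frac2{\max\{|\omega|,\epsilon\}}\right)
\]
iterations we obtain a strictly feasible point, an exact certificate of strict infeasibility, or a proof that $|\omega|\le\epsilon$.
\item If $(P)$ is strictly primal-dual feasible, we obtain $x$ and $y$ with $Ax\in\inte D$, $y\in\inte D_*$ and $A^\top y=-c$ within $O(\sqrt\vartheta\ln(2/\sigma_f))$ iterations.
\item If $(P)$ is strongly unbounded and $\epsilon>0$ is small enough (depending on the instance), we obtain $x$ with $Ax\in\inte D$ and $\ip cx<-1/\epsilon$ within $O\big(\sqrt\vartheta\ln\big(\frac2\omega(1+\frac{t_d}{\vartheta\epsilon})\big)\big)$ iterations.
\end{enumerate}
\end{theorem}
\begin{proof}
Part (a) follows from the two lemmas. For (b) and (c) we also apply them to the cone $K\times\R_+$, with barrier $F(u)-\nu\ln r$ and reference points $(u^0,1)$ and $\frac12(\pi^0,1)$. We write $\tilde\omega$ for the measure of a subspace $\tilde L$ with respect to this cone.

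(b) Pairing the two vectors in \eqref{sigma} and using $\ip{\bar\pi}{\bar u}=1$ gives $\ip{\pi^0}{\bar u}+\ip{\bar\pi}{u^0}\le2/\sigma_f$, as in the proof of \cite{KT}-Theorem 5.1. Lemma \ref{lem:omega} yields $\omega\ge\sigma_f^2/2$, so (a) finds $x$. Next let $\tilde L:=\{(Ax,0,-\ip cx/(2\vartheta)):x\in\R^n\}$. Then $(\bar\pi,1)\in\tilde L^\perp$, and Lemma \ref{lem:omega} yields $\tilde\omega\le-2\sigma_f^2/3$. Lemma \ref{lem:alg} finds a point $(-y,r,\tau)\in\tilde L^\perp$ in the interior of $K^*\times\R_+$, and $2\vartheta y/\tau$ is the required dual vector.

(c) Let $(u,\omega)$ solve \eqref{omega}, and scale $u+\omega u^0$ to the form $\hat u=(A\hat x,1)$. Then $\hat u-au^0\in K$ for some $a\le1$ with $a/\ip{\pi^0}{\hat u}=\omega/(1+\omega)$. By (F3), $\ip{\pi^0}{\hat u}\ge1/2$, so $a\ge\omega/4$. Since $y^0\in\inte D_*$, conic duality gives
\begin{equation}\label{td}
t_d-1=\min\{-\ip{y^0}{Ah}:\ Ah\in\rec(D),\ \ip ch=-1\}.
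\end{equation}
Let $h$ be a minimizer. Assume $\epsilon|\ip c{\hat x}|\le1$, and put $k:=\ip c{\hat x}+2/\epsilon\in[0,3/\epsilon]$. The subspace $\tilde L:=\{(Ax,\tau,-\epsilon\ip cx-\tau):x\in\R^n,\tau\in\R\}$ contains $(A\hat x+kAh,1,1)$. By Lemma \ref{lem:omega}, $\tilde\omega>0$ and
\[
\frac1{\tilde\omega}\le\frac1{2a}\left(\ip{\pi^0}{\hat u}+\frac{3t_d}{2\vartheta\epsilon}+1\right)\le\frac3\omega\left(1+\frac{t_d}{\vartheta\epsilon}\right).
\]
Lemma \ref{lem:alg} finds a point of $\tilde L$ in the interior of $K\times\R_+$, and we return the corresponding $x/\tau$.
\end{proof}

\begin{remark}
Part (a) implies the bound $O(\sqrt\vartheta\ln(t_pB_p))$ of \cite{KT}-Proposition 7.1, in which the norms of the starting data are suppressed. Indeed, if $\omega<0$, then
\[
\frac1{|\omega|}\le t_p\left(2+\frac{|\ip{y^0}{z^0}|+\|A^\top y^0\|B_p}{\vartheta}\right).
\]
To see this, let $(u,\omega)$ solve \eqref{omega}. The interior point $u+|\omega|u^0$ has the form $2|\omega|t\,(Ax+z^0/t,1)$ with $1/2\le t<t_p$, and its product with $\pi^0$ is at least $1$.
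\end{remark}

\section{Barriers from smoothed convex functions}\label{sec:barrier}
We now turn to lower bounds. A \emph{family} is a $C^\infty$ function $q(s,z)$ on $\R\times\R^k$ such that the eigenvalues of $q_{zz}$ stay in a compact subset of $(0,\infty)$. We think of $q(s,\cdot)$ as a convex function smoothed at the length scale $e^{-s/2}$. We always write $\lambda=e^s$.

\begin{definition}
Let $M\ge1$ and $w:\R\to(0,\infty)$. For a direction $h=(\dot s,\dot z)$, put $|h|^2:=\lambda q_{zz}[\dot z,\dot z]+w(s)\dot s^2$. The family $q$ is \emph{$(M,w)$-regular} if, at every point and for every $h$,
\begin{equation}\label{reg}
\lambda|q_s|\le Mw,\qquad \lambda|D^2q[h,h]|\le M|h|^2,\qquad \lambda|D^3q[h,h,h]|\le M|h|^2(|h|+|\dot s|).
\end{equation}
\end{definition}

We call $w$ the \emph{weight}. By polarization, $\lambda|D^2q[h,h']|\le M|h||h'|$. Conditions \eqref{reg} are pointwise. They are preserved if we increase $w$, apply an isometry to $z$, add an affine function of $z$, or add $\frac12\|\cdot\|^2$ in new variables.

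\begin{lemma}\label{lem:calc}
Let $q$ be $(M,w)$-regular.
\begin{enumerate}[(a)]
\item For $a>0$, the family $q^a(s,z):=a^2q(s+2\ln a,z/a)$ is $(M,w(\cdot+2\ln a))$-regular.
\item A sum of $(M,w_i)$-regular families in separate groups of $z$-variables is $(M,\sum w_i)$-regular.
\item The LF conjugate $q^*(s,y)$ of $q$ with respect to $z$ is $(M(M+1)^3,w)$-regular.
\end{enumerate}
\end{lemma}
\begin{proof}
Parts (a) and (b) follow from \eqref{reg} by substitution and summation. For (c), let $\varphi$ be the restriction of $q^*$ to a line with direction $h^*=(\dot s,\dot y)$. Along the line define $z$ by $q_z(s,z)=y$, and put $h=(\dot s,\dot z)$, so that $\dot y=q_{zz}\dot z+q_{sz}\dot s$. We have $q^*_s=-q_s$, $q^*_{yy}=q_{zz}^{-1}$, and
\[
\varphi''=2\ip{\dot y}{\dot z}-D^2q[h,h]=q_{zz}[\dot z,\dot z]-q_{ss}\dot s^2,\qquad \varphi'''=-D^3q[h,h,h],
\]
since the terms containing $\ddot z$ cancel. The relation between $\dot y$ and $\dot z$ gives
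\[
(\lambda q_{zz}[\dot z,\dot z])^{1/2}\le(\lambda q^*_{yy}[\dot y,\dot y])^{1/2}+M\sqrt w\,|\dot s|.
\]
Hence $|h|\le(M+1)|h^*|$, and (c) follows.
\end{proof}

\begin{lemma}\label{lem:barrier}
Let $q$ be $(M,W)$-regular with a constant weight $W\ge1$, and let $\Gamma:=40M^2W$. Then $q(\infty,z):=\lim_{s\to\infty}q(s,z)$ exists. There is $\beta_0\ge1$, depending only on $M$, such that
\begin{equation}\label{Phiq}
\Phi_q(r,z):=\sup_{\lambda>0}\{\lambda(q(\ln\lambda,z)-r)+\Gamma\ln\lambda\}
\end{equation}
has the following properties.
\begin{enumerate}[(a)]
\item For $\beta\ge\beta_0$, $\beta\Phi_q$ is a $\frac32\beta\Gamma$-s.c.\ barrier with domain $\{(r,z):r>q(\infty,z)\}$.
\item The expression in braces is concave in $\lambda$. In the domain it has a unique maximizer $\lambda$, and $\Phi_q'(r,z)=(-\lambda,\lambda q_z(\ln\lambda,z))$.
\item If another $(M,W)$-regular family $\tilde q$ equals $q$ near this point $(\ln\lambda,z)$, then $\Phi_{\tilde q}=\Phi_q$ near $(r,z)$.
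\end{enumerate}
\end{lemma}
\begin{proof}
Integrating the first inequality in \eqref{reg} shows that the limit exists and that
\begin{equation}\label{limit}
\lambda|q(\ln\lambda,z)-q(\infty,z)|\le MW.
\end{equation}
So $\Phi_q$ is finite exactly on the stated domain. It is the LF conjugate, evaluated at $(-r,z)$, of
\[
\Psi(\lambda,y):=\lambda q^*(\ln\lambda,y/\lambda)-\Gamma\ln\lambda,\qquad\lambda>0.
\]
As $q^*(s,\cdot)\ge-q(s,0)$, \eqref{limit} shows that $\Psi\to+\infty$ when $\lambda\to0$.

Fix a point $(\lambda,y)$ and a direction $(\dot\lambda,\dot y)$. Put $a:=\dot\lambda/\lambda$, $k:=(\dot y-ay)/\lambda$ and $h:=(a,k)$. Along this line, the first term of $\Psi$ equals $\lambda(1+at)\varphi(t/(1+at))$, where
\[
\varphi(\tau):=q^*(s-\ln(1-a\tau),\,y/\lambda+\tau k).
\]
At $t=0$ we therefore have
\begin{align*}
\Psi''&=\lambda\varphi''+\Gamma a^2,& \varphi''&=D^2q^*[h,h]+a^2q^*_s,\\
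\Psi'''&=\lambda(\varphi'''-3a\varphi'')-2\Gamma a^3,& \varphi'''&=D^3q^*[h,h,h]+3aD^2q^*[h,(a,0)]+2a^3q^*_s.
\end{align*}
Let $X^2:=\lambda q^*_{yy}[k,k]$ and $Y^2:=Wa^2$, so that $|h|^2=X^2+Y^2$. By the preceding proof, $D^2q^*[h,h]=q_{zz}^{-1}[k-aq_{sz},k-aq_{sz}]-a^2q_{ss}$. Also $\lambda q_{zz}^{-1}[q_{sz},q_{sz}]\le M^2W$ by polarization. Hence
\[
|\lambda\varphi''-X^2|\le2MXY+3M^2Y^2\le\tfrac12X^2+5M^2Y^2,
\]
and so
\[
\tfrac12|h|^2\le\tfrac12(X^2+\Gamma a^2)\le\Psi''\le\tfrac32(X^2+\Gamma a^2).
\]
Since $|a|\le|h|$, Lemma \ref{lem:calc}(c) bounds every term of $\Psi'''$ by $C(M)|h|^3$. Thus $\beta\Psi(\cdot/\beta)$ is s.c.\ for $\beta\ge\beta_0(M)$. The radial direction $(\dot\lambda,\dot y)=(\lambda,y)$ has $a=1$ and $k=0$, so $\Psi''\le\frac32\Gamma$ in that direction. Now (F1) gives (a).

The expression in \eqref{Phiq} is the supremum over $y$ of the concave function $-\lambda r+\ip yz-\Psi(\lambda,y)$. Together with (F1), this gives (b). The maximizer depends continuously on $(r,z)$. Near the given point it is stationary, and hence optimal, for $\tilde q$ as well. This gives (c).
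\end{proof}

Our building block is a smoothing of $\frac12x^2+N|x|$ that is exactly quadratic near the origin. What matters is that its weight decays as $s\to\pm\infty$.

\begin{lemma}\label{lem:psi}
For every $N\ge1$ there is an $(O(1),Ne^{-|s|/2})$-regular family $\psi(s,x)$ on $\R\times\R$ such that
\begin{enumerate}[(a)]
\item $1\le\psi_{xx}\le1+N\min\{1,e^{s/2}\}$ and $|\psi_x-x|\le N$;
\item $\psi=x^2/2$ for $|x|\le\max\{1,e^{-s/2}\}$;
\item for $s\ge1$, $\psi$ does not depend on $s$, and for $|x|\ge4$ it equals $x^2/2+N(|x|-x_0)$, with a constant $x_0\in[1,4]$.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix an even $C^\infty$ function $\phi:\R\to[0,1]$ that equals $1$ on $[0,1]\cup[4,\infty)$, equals $0$ on $[2,3]$, and is monotone on $[1,2]$ and on $[3,4]$. For $\mu>0$ let
\[
\bar p(\mu,u):=\frac{1-\phi(u)^2}{1+\mu\phi(u)^2},\qquad p:=\frac{\bar p}{\int_0^4\bar p(\mu,v)\,dv},\qquad \chi(\mu,u):=\int_0^{|u|}(|u|-v)p(\mu,v)\,dv.
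\]
The normalizing integral lies in $[1,3]$, and $p\le1$. Let $\ln b(s)$ be the convolution of $\max\{0,-s/2\}$ with a fixed even smooth probability density supported in $[-1,1]$. Then $b\ge\max\{1,e^{-s/2}\}$, with equality for $|s|\ge1$, and the derivatives of $\ln b$ are bounded. Define
\[
\psi:=x^2/2+E,\qquad E(s,x):=Nb\,\chi(\mu,u),\qquad \mu:=N/b,\quad u:=x/b.
\]
Then $E_x=N\chi_u$ and $E_{xx}=\mu p$, which gives (a)--(c).

For regularity we may assume $u\ge0$. Put $H:=\psi_{xx}=1+\mu p\le1+\mu$ and $\bar H:=\min\{\mu,H\}\ge\mu p$. Since $(1+\mu)/(1+\mu\phi^2)=1+\mu\bar p\le3H$, we have
\begin{equation}\label{pu}
\mu|p_u|\le\frac{1+\mu}{1+\mu\phi^2}\cdot\frac{2\mu\phi|\phi'|}{1+\mu\phi^2}\lesssim H\min\{\mu,\sqrt H\}\lesssim\bar H\sqrt H.
\end{equation}
The last step uses $H\le2$ when $\mu\le1$, and $H\le2\bar H$ when $\mu\ge1$.

Let $\mathcal D:=\mu\partial_\mu$ and $g:=\mu\phi^2/(1+\mu\phi^2)\in[0,1]$. Then $\mathcal D\bar p=-g\bar p$ and $\mathcal Dg=g(1-g)$, so $|\mathcal D^jp|\lesssim p$ for $j\le3$. For $1\le j\le3$ and $u\le4$,
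\[
\mathcal D^j\chi_u=\int_0^u\mathcal D^jp\,dv=-\int_u^4\mathcal D^jp\,dv.
\]
As $p$ is nondecreasing on $[0,3]$ and nonincreasing on $[2,4]$, one of these two expressions gives $|\mathcal D^j\chi_u|\lesssim p$. With $\Theta:=\mathcal D+u\partial_u$, we obtain for $u\le4$
\begin{gather*}
|\chi|+|\Theta\chi|+|\Theta^2\chi|\lesssim1,\qquad|\Theta^3\chi|\lesssim1+|p_u|,\\
|\Theta\chi_u|\lesssim p,\qquad|\Theta^2\chi_u|+|\Theta p|\lesssim p+|p_u|.
\end{gather*}

If $s\ge1$, all $s$-derivatives vanish, and $\lambda|\psi_{xxx}|\lesssim(\lambda H)^{3/2}$ by \eqref{pu}. So let $s<1$. Then $\lambda b^2\asymp1$ and $\mu\asymp Ne^{-|s|/2}$. On functions of $(\mu,u)$, the operator $\partial_s$ acts as $-(\ln b)'\Theta$. For $u\le4$ the estimates above give
\begin{align*}
\lambda(|E_s|+|E_{ss}|)&\lesssim\mu,& \lambda|E_{sx}|&\lesssim\lambda^{1/2}\bar H,& \lambda|E_{sss}|&\lesssim\mu\sqrt H,\\
\lambda|E_{ssx}|&\lesssim\lambda^{1/2}\bar H\sqrt H,& \lambda|E_{sxx}|&\lesssim\lambda\bar H\sqrt H,& \lambda|E_{xxx}|&\lesssim\lambda^{3/2}\bar H\sqrt H.
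\end{align*}
These also hold for $u\ge4$, where $E=Nx-Nb\int_0^4vp\,dv$. Put $X:=\sqrt{\lambda H}|\dot x|$ and $Y:=\sqrt\mu|\dot s|$. Note that $\bar H\le\sqrt{\mu H}$ and $\sqrt H|\dot s|\le Y+|\dot s|$. We conclude that
\[
\lambda|D^2\psi[h,h]|\lesssim Y^2+XY+X^2,\qquad \lambda|D^3\psi[h,h,h]|\lesssim Y^2(Y+|\dot s|)+Y^2X+YX^2+X^3,
\]
which proves \eqref{reg}.
\end{proof}

Let $\ell:=\psi^*$. This family is $(O(1),Ne^{-|s|/2})$-regular by Lemma \ref{lem:calc}(c). It also satisfies (b) and $|\ell_x-x|\le N$, and its second derivatives are the reciprocals of those of $\psi$. For $s\ge1$ and $x\ge N+4$ we have $\ell_x=x-N$. We write $\tilde\psi^a:=\psi^a-x^2/2$ and $\tilde\ell^a:=\ell^a-x^2/2$. Both vanish for $|x|\le\max\{a,e^{-s/2}\}$.

\section{Hard instances}\label{sec:hard}
Let $N\ge20$ be an integer larger than a suitable absolute constant, and let $1\le T\le\lceil N\ln N\rceil$. Put
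\[
\theta:=\frac N{N+10},\quad a_i:=\theta^i,\quad \zeta:=\frac{N+10}{\sqrt2},\quad \bar a:=\frac{2\zeta}N,\quad R:=N^{20},\quad\gamma:=N^{-33}.
\]
Then $21\le\zeta\le N+4$, $1\le\bar a\le3$, and $a_T\ge e^{-10T/N}\ge N^{-11}$. The variable $z$ now ranges over $\R^n\oplus\R^n$, whose blocks are numbered $0$ and $1$. We call $\mathcal L:=\{(x,x):x\in\R^n\}$ the \emph{diagonal}.

\subsection{A chain}
Let $v_0,\dots,v_T\in\R^n$ be orthonormal. Let $\iota_i(v)$ be the vector with $v$ in block $i\bmod2$ and zero in the other block. The vectors
\[
f_{-1}:=\iota_1(v_0),\qquad f_i:=\frac{\iota_i(v_i+v_{i+1})}{\sqrt2},\quad d_i:=\frac{\iota_i(v_i-v_{i+1})}{\sqrt2}\quad(0\le i<T),\qquad f_T:=\iota_T(v_T)
\]
are orthonormal. For $1\le k\le T$ define
\begin{gather*}
P_k(s,z):=\tilde\psi^{\bar a}(s,\ip{f_{-1}}z-2\zeta)+\sum_{i=0}^{k-1}\left[\tilde\ell^{a_i}(s,\ip{f_i}z)+\tilde\psi^{a_i}(s,\ip{d_i}z)\right],\\
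P_+:=P_T+\tilde\ell^{a_T}(s,\ip{f_T}z),\qquad P_-:=P_T+\tilde\psi^{a_T}(s,\ip{f_T}z).
\end{gather*}
Note that $P_k$ depends only on $v_0,\dots,v_k$. For $s\ge1$ and $\ip{f_{-1}}z\le\zeta+1$, the first term of $P_k$ equals
\begin{equation}\label{driver}
q_0-2\zeta\ip{f_{-1}}z,\qquad\text{where } q_0:=2\zeta(2\zeta-\bar ax_0)\in[0,4\zeta^2].
\end{equation}
Finally, put $V:=q_0-\zeta^2$, $\Delta:=\zeta^2a_T^2/4$, and
\[
z^*:=\zeta\sum_{i=0}^Ta_i(v_i,v_i)\in\mathcal L,\qquad y^*:=\zeta\sum_{i=0}^T(-1)^ia_i(v_i,-v_i)\in\mathcal L^\perp.
\]

\begin{lemma}\label{lem:chain}
Let $P$ be one of $P_1,\dots,P_T,P_+,P_-$, and let $q:=\frac12\|z\|^2+P$.
\begin{enumerate}[(a)]
\item $q$ is $(O(1),w)$-regular with $w(s):=N^2\min\{1,e^{s/2}\}$. Moreover $\|P_z\|\le N^2$ and $q_{zz}\succeq(1+N\min\{1,e^{s/2}\})^{-1}I$.
\item If $P=P_T$ and $\|z-z^*\|\le a_T$, then $q(\infty,z)=V+\ip{y^*}{z-z^*}+\frac12\|z-z^*\|^2$.
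\item If $P=P_+$, then $q(\infty,z^*)\le V-\Delta$. If $P=P_-$, then $q(\infty,\cdot)\ge V+\Delta$ on $\mathcal L$.
\item The minimizer of $q(\infty,\cdot)$ on $\mathcal L$ has norm at most $N^2$. In particular, $\|z^*\|\le N^2$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) The family $q$ is separable in an orthonormal basis. By Lemma \ref{lem:calc} and $1/(1-\theta)\le0.15N$, it is regular with weight at most
\[
Ne^{-|s/2+\ln\bar a|}+2N\sum_{i\ge0}e^{-|s/2+i\ln\theta|}\le N(3+0.6N)\min\{1,e^{s/2}\}\le w(s).
\]
Similarly, $\|P_z\|\le N(\bar a+2\sum a_i)\le N^2$. The bound on $q_{zz}$ comes from Lemma \ref{lem:psi}(a).

(b) We omit the argument $s=\infty$. For $0\le i<T$ we have $\ip{f_i}{z^*}=(N+5)a_i$ and $\ip{d_i}{z^*}=5a_i$. Also $\ip{f_{-1}}{z^*}=\zeta$. So every term of $P_T$ is affine on the ball in question. The gradient of $q$ at $z^*$ is
\[
-\zeta f_{-1}+\sum_{i=0}^{T-1}a_i(5f_i+(N+5)d_i)+\zeta a_Tf_T=y^*.
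\]
Since $\psi'(5)=N+5$, we have $\ell(N+5)+\psi(5)=5(N+5)=\frac12\zeta^2(1-\theta^2)$. Summing over the coordinates gives
\[
q(z^*)=\left(\tfrac12\zeta^2+q_0-2\zeta^2\right)+\tfrac12\zeta^2(1-a_T^2)+\tfrac12\zeta^2a_T^2=V.
\]

(c) Let $\Delta':=a_T^2(\zeta^2/2-\ell(\zeta))$. As $\ell'\le4$ on $[0,N+4]$, we have $\ell(\zeta)\le4\zeta\le\zeta^2/4$, so $\Delta'\ge\Delta$. For $P_+$, the value at $z^*$ is $V-\Delta'$. For $P_-$, let $z\in\mathcal L$ and $x:=\ip{f_T}z$. The function $\frac12\|z\|^2+P_T-\frac12x^2$ is convex and $y^*\perp\mathcal L$, so
\[
q(z)\ge V+\tfrac12(x-\zeta a_T)^2+\tilde\psi^{a_T}(x)=V+\tfrac12\zeta^2a_T^2-\zeta a_Tx+\psi^{a_T}(x)\ge V+\Delta'.
\]
The last step is the Fenchel-Young inequality.

(d) The minimizer equals the projection of $-P_z$ onto $\mathcal L$. For $P=P_T$ it is $z^*$, by (b).
\end{proof}

\subsection{Localization}
To reuse the same space many times, we confine $P$ to a bounded region. Multiplying $P$ by a cutoff function could destroy self-concordance, so we increase the smoothing with $\|z\|$ instead. For $P$ and $q$ as in Lemma \ref{lem:chain}, let
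\[
S(s,z):=-\ln\left(e^{-s}+\|z\|^4/R^2\right),\qquad G(s,z):=P(S(s,z),z),\qquad \hat q:=\tfrac12\|z\|^2+G.
\]
We write $G_k,G_\pm$ and $\hat q_k,\hat q_\pm$ for the functions that correspond to $P_k,P_\pm$.

\begin{lemma}\label{lem:local}
\begin{enumerate}[(a)]
\item $G$ vanishes outside the closed set $\{\|z\|\le2R,\ e^{-s/2}\le3R\}$.
\item $G(s,z)=P(\infty,z)$ if $\|z\|\le N^3$ and $e^{-s/2}\le N^{-12}$.
\item $\hat q$ is $(M,N^2)$-regular for an absolute constant $M$, and $\hat q_{zz}\succeq I/(3N)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Outside the set in (a) we have $e^{-S/2}\ge\max\{e^{-s/2},\|z\|^2/R\}\ge\|z\|+2\zeta$, so every term of $P$ vanishes. In (b) we have $e^{-S}\le2N^{-24}\le a_T^2/e$, so Lemma \ref{lem:psi}(c) applies to every term.

For (c) we may assume $\lambda^{-1/2}\le3R$. All derivatives of $q$ below are taken at $(S,z)$. Fix $h=(\dot s,\dot z)$ and put
\begin{gather*}
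\Lambda:=e^S,\qquad\kappa:=\Lambda/\lambda\le1,\qquad\bar w:=w(S)/\kappa,\\
X^2:=\lambda q_{zz}[\dot z,\dot z],\qquad Y^2:=\Lambda^{1/2}\|\dot z\|^2/R,\qquad U^2:=X^2+N^2\dot s^2.
\end{gather*}
Since $\|z\|^4\le R^2/\Lambda$, the $j$th derivative of $e^{-S}$ along $h$ is $O(\Lambda^{-1}(\kappa|\dot s|^j+Y^j))$. By the chain rule and Young's inequality, the derivatives of $S$ along $h$ satisfy
\[
|S^{(j)}|\lesssim\kappa|\dot s|^j+Y^j,\qquad j=1,2,3.
\]
Lemma \ref{lem:chain}(a) gives
\[
\bar wY^2\le\frac{N^2\lambda\|\dot z\|^2}R\le\frac{2N^3}RX^2,\qquad
Y^2\le\frac{\Lambda^{1/2}(1+N\Lambda^{1/2})}{R\lambda}X^2\le4X^2.
\]
Consequently,
\begin{equation}\label{S}
\bar w(|S'|^2+|S''|)\lesssim N^2\dot s^2+\frac{N^3}RX^2,\qquad |S'|^2+|S''|\lesssim U^2,\qquad\bar w|S'''|\lesssim U^3.
\end{equation}
Let $h':=(S',\dot z)$. Its squared norm for the family $q$ is $\kappa(X^2+\bar w|S'|^2)\lesssim\kappa U^2$. Dividing \eqref{reg} by $\kappa$, we get
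\[
\lambda(|q_s|+|q_{ss}|)\lesssim\bar w,\qquad\lambda|\ip{q_{sz}}{\dot z}|\lesssim\sqrt{\bar w}\,X,\qquad\lambda|D^3q[h',h',h']|\lesssim U^3.
\]
Since $\hat q(s,z)=q(S,z)$, we have $\hat q_s=\kappa q_s$ and
\begin{align*}
D^2\hat q[h,h]&=q_{zz}[\dot z,\dot z]+2S'\ip{q_{sz}}{\dot z}+q_{ss}(S')^2+q_sS'',\\
D^3\hat q[h,h,h]&=D^3q[h',h',h']+3S''\left(q_{ss}S'+\ip{q_{sz}}{\dot z}\right)+q_sS'''.
\end{align*}
By \eqref{S}, these give $\lambda|\hat q_s|\lesssim N^2$, $\lambda|D^2\hat q[h,h]|\lesssim U^2$ and $\lambda|D^3\hat q[h,h,h]|\lesssim U^3$. In the last estimate we used $\sqrt{\bar w}|S''|=(\bar w|S''|)^{1/2}|S''|^{1/2}\lesssim U^2$. When $\dot s=0$, the same formulas give $|\lambda\hat q_{zz}[\dot z,\dot z]-X^2|\lesssim(N^3/R)^{1/2}X^2$. For large $N$, it follows that $\frac12q_{zz}\preceq\hat q_{zz}\preceq2q_{zz}$. So $U\asymp|h|$ for the family $\hat q$ with weight $N^2$, and (c) follows.
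\end{proof}

\subsection{Nesting}
We place $J\ge1$ localized chains, called \emph{stages}, one inside another. The vector $v_0$ is fixed. Each stage $j=0,\dots,J-1$ has its own vectors $v_1,\dots,v_T$, and hence its own $G_k$, $z_j^*$ and $y_j^*$. Put
\[
\bar z_j:=\sum_{i<j}\gamma^iz_i^*\in\mathcal L,\qquad\bar y_j:=\sum_{i<j}\gamma^iy_i^*\in\mathcal L^\perp,\qquad V_j:=V\sum_{i<j}\gamma^{2i}.
\]
Let $\mathcal E_j\subset\R^n$ be the orthogonal complement of $v_0$ and of the blocks of $\bar z_j$ and $\bar y_j$. Its dimension is at least $n-3$. We require the vectors $v_1,\dots,v_T$ of stage $j$ to lie in $\mathcal E_j$. The \emph{coordinates} and the \emph{region} of stage $j$ are
\[
(s',z'):=\left(s+2j\ln\gamma,\ \gamma^{-j}(z-\bar z_j)\right),\qquad\Omega_j:=\{(s,z):\|z'\|<4R,\ e^{-s'/2}<4R\}.
\]
Starting from $q_{-1,T}:=\frac12\|z\|^2$, define
\[
q_{j,k}(s,z):=q_{j-1,T}(s,z)+\gamma^{2j}G_k(s',z'),\qquad1\le k\le T.
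\]
In the last stage we also allow $k=\pm$, and we write $q_\pm:=q_{J-1,\pm}$. Let $\bar\Delta:=\gamma^{2(J-1)}\Delta$.

\begin{lemma}\label{lem:nest}
Every $q_{j,k}$ is $(M,N^2)$-regular, with $M$ as in Lemma \ref{lem:local}, and
\begin{equation}\label{stage}
q_{j,k}(s,z)=V_j+\gamma^j\ip{\bar y_j}{z'}+\gamma^{2j}\hat q_k(s',z')\qquad\text{on }\Omega_j.
\end{equation}
Moreover, $q_+(\infty,\bar z_J)\le V_J-\bar\Delta$, and $q_-(\infty,\cdot)\ge V_J+\bar\Delta$ on $\mathcal L$.
\end{lemma}
\begin{proof}
Formula \eqref{stage} is clear for $j=0$. Since $4R\gamma\le N^{-12}\le a_T$, in the coordinates of stage $j$ we have
\begin{equation}\label{incl}
\Omega_{j+1}\subset\{\|z'-z_j^*\|\le a_T,\ e^{-s'/2}\le N^{-12}\}\subset\Omega_j.
\end{equation}
So Lemmas \ref{lem:local}(b) and \ref{lem:chain}(b), together with $\ip{\bar y_j}{z_j^*}=0$, carry \eqref{stage} from $j$ to $j+1$. On $\Omega_j$, regularity follows from \eqref{stage} and Lemma \ref{lem:calc}(a). Near every other point, $q_{j,k}=q_{j-1,T}$. Thus neither $M$ nor the weight grows with $j$.

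For the last two claims, apply \eqref{stage} with $j=J-1$ and $s\to\infty$. The linear term vanishes on $\mathcal L$, and $G_\pm=P_\pm$ in the limit for $\|z'\|\le N^3$. By Lemma \ref{lem:chain}(d), this ball contains in its interior both $z^*_{J-1}$ and the minimizer on $\mathcal L$ of $\frac12\|z'\|^2+P_-(\infty,z')$. The latter point gives a local, hence global, minimizer of the convex function $q_-(\infty,\cdot)$ on $\mathcal L$. Now use Lemma \ref{lem:chain}(c).
\end{proof}

\subsection{The barriers}
Let $\Gamma:=40M^2N^2\ge30\zeta^2$. Assume that $\beta:=\vartheta/(3\Gamma)$ is at least $\beta_0$, and put $t_0:=q_0-V_J+\Gamma/3$. Since $|V_J|\le6\zeta^2$, we have $0<t_0<\Gamma$. Define
\begin{equation}\label{hardPhi}
\Phi_{j,k}(t,z):=\beta\,\Phi_{q_{j,k}}(t+V_J,z)-\beta\Gamma\ln\left(\Gamma+t_0-t-6\zeta\ip{f_{-1}}z\right),\qquad\Phi_\pm:=\Phi_{J-1,\pm}.
\end{equation}
By Lemma \ref{lem:barrier}, these are s.c.\ barriers with parameter $\frac52\beta\Gamma\le\vartheta$. Their domains are bounded, because $q_{j,k}(\infty,\cdot)$ grows quadratically. Let $D_\pm$ be the closure of the domain of $\Phi_\pm$.

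Near $(s,z)=(\ln3,0)$, each $q_{j,k}$ equals $\frac12\|z\|^2$ plus the affine function \eqref{driver}. So at $(t,z)=(t_0,0)$ the maximizer in \eqref{Phiq} is $\lambda=3$, and
\begin{equation}\label{start}
(t_0,0)\in\inte D_\pm,\qquad\Phi_\pm'(t_0,0)=(-2\beta,0).
\end{equation}
Also $6\zeta\ip{f_{-1}}{\bar z_J}\le12\zeta^2<\Gamma$, so Lemma \ref{lem:nest} gives
\begin{equation}\label{gap}
(-\bar\Delta,\bar z_J)\in D_+,\qquad(0,\bar z_J)\in\inte D_+,\qquad t\ge\bar\Delta\ \text{ whenever }(t,x,x)\in D_-.
\end{equation}

\section{Lower bounds for status determination}\label{sec:lower}
We first show that a query reveals at most one new vector of the chain. Let $\Pi_j$ be the orthogonal projection onto $\mathcal E_j\oplus\mathcal E_j$. Consider a query, primal or dual, whose component in $\R^n\oplus\R^n$ is $\eta=(\eta_0,\eta_1)$. For $1\le k\le T$, we call it \emph{$(j,k)$-blind} if the vectors of stage $j$ satisfy
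\[
|\ip{v_i}{\eta_l}|\le\gamma\|\Pi_j\eta\|\qquad\text{for }k\le i\le T\text{ and }l=0,1.
\]

\begin{lemma}\label{lem:blind}
A $(j,k)$-blind query has the same answer for $\Phi_+$, $\Phi_-$ and $\Phi_{j,k}$. The same holds for the LH barriers obtained from these three by (F4).
\end{lemma}
\begin{proof}
Call the vectors $f_i$ and $d_i$ of stage $j$ with $i\ge k$ \emph{hidden}. Each hidden vector $g$ lies in the range of $\Pi_j$, and $|\ip g\eta|\le\sqrt2\gamma\|\Pi_j\eta\|$. Call $(s,z)$ \emph{safe} if $(s,z)\notin\Omega_j$, or if $|\ip g{z'}|<a_T$ for all hidden $g$.

Near a safe point we have $q_\pm=q_{j,k}$. Outside $\Omega_j$, this follows from Lemma \ref{lem:local}(a) and \eqref{incl}. In the other case, the remaining terms of stage $j$ vanish nearby. The later stages vanish as well, since $\ip{f_T}{z'}\ge(\zeta-1)a_T$ on $\Omega_{j+1}$ by \eqref{incl}.

Consider a primal query $(t,z)$. We have $\Pi_jz=\gamma^j\Pi_jz'$. So if $\|z'\|<4R$, then $|\ip g{z'}|\le4\sqrt2R\gamma<a_T$ for all hidden $g$. Hence $(s,z)$ is safe for every $s$. By Lemma \ref{lem:barrier}(a) and (c), the answers agree.

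Consider a dual query $y$. The domain of $\Phi_{j,k}$ is bounded, so $y=\Phi_{j,k}'(t,z)$ for some $(t,z)$. Let $\lambda=e^s$ be the corresponding maximizer in \eqref{Phiq}. We claim that $(s,z)$ is safe. Suppose that it lies in $\Omega_j$, and let $\xi:=\nabla_{z'}\hat q_k(s',z')$. The projection $\Pi_j$ annihilates $f_{-1}$ and $\bar y_j$. So \eqref{stage}, \eqref{hardPhi} and Lemma \ref{lem:barrier}(b) give
\[
\Pi_j\eta=\beta\lambda\gamma^j\,\Pi_j\xi.
\]
The gradient map of $\hat q_k(s',\cdot)$ is injective and is the identity outside the ball of radius $2R$. Hence $\|\xi\|<4R$, and $|\ip g\xi|\le4\sqrt2R\gamma$ for hidden $g$. The function $\hat q_k(s',\cdot)$ is invariant under reflection in $g^\perp$, so its derivative along $g$ vanishes on $g^\perp$. By Lemma \ref{lem:local}(c),
\[
|\ip g{z'}|\le3N|\ip g\xi|\le17N^{-12}<a_T.
\]
This proves the claim. The three barriers therefore agree near $(t,z)$, and by (F1) their conjugates agree near $y$.

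Blindness is invariant under scaling $\eta$. This settles the primal queries to the LH barriers. Their conjugates are
\[
F_*(y,r)=\sup_{\tau>0}\{400\,\Phi_*(\tau y/400)+\tau r+\nu\ln\tau\},
\]
so the three values at a blind query agree, whether finite or not. If they are finite, write $(y,r)=F'(u,\tau)$ for the barrier $F$ obtained from $\Phi_{j,k}$. Then $\Phi_{j,k}'(u/\tau)$ is a positive multiple of $y$. By the previous paragraph the three barriers agree near $u/\tau$, and (F1) applies again.
\end{proof}

\begin{theorem}\label{thm:lower}
There are absolute constants $c_0,\rho_0,\vartheta_0,m_0>0$ with the following property. Let $\vartheta\ge\vartheta_0$, $m\ge m_0$ and $0<\rho\le\rho_0$. Consider one of the following tasks, for instances with a $\vartheta$-s.c.\ barrier in dimension at most $m$.
\begin{enumerate}[(a)]
\item Given that $D$ is compact and $|\omega|\ge\rho$, decide whether $(P)$ is feasible.
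\item Given that $D$ is compact, $z^0=0$ and $A^\top y^0=-c$ (so that $\sigma_f=1$), find the optimal value up to the error $\epsilon:=\rho\vartheta$.
\item Given that $(P)$ is strictly unbounded, $z^0=0$ (so that $\omega=1$) and $t_d\le2$, find a feasible $x$ with $\ip cx\le-1/\epsilon$, where $\epsilon:=\rho/\vartheta$.
\end{enumerate}
Every deterministic algorithm for the task makes, on some instance, at least
\[
c_0\min\left\{\sqrt\vartheta,\frac m{\ln m}\right\}\ln\frac1\rho
\]
queries. If $Q\ge2$ and $m\ge\vartheta^{34}\ln Q$, then every randomized algorithm that makes at most $Q$ queries and succeeds with probability at least $2/3$ on each instance needs at least $c_0\sqrt\vartheta\ln(1/\rho)$ rounds in the worst case.
\end{theorem}
\begin{proof}
\emph{Parameters.} Let $n:=\lfloor m/2\rfloor-1$ and $N:=\lfloor c_1\min\{\sqrt\vartheta,m/\ln m\}\rfloor$. We take the absolute constant $c_1\le1$ so small that $\vartheta/800\ge3\beta_0\Gamma$ and $n\ge3\lceil N\ln N\rceil+3$. Then we take $\vartheta_0$ and $m_0$ so large that $N$ meets the requirement of Section \ref{sec:hard}. Put
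\[
N_1:=\left\lceil\frac{N\ln(1/\rho)}{300}\right\rceil,\qquad T:=\min\{N_1,\lceil N\ln N\rceil\},\qquad J:=\lceil N_1/T\rceil.
\]
Then $N_1\le JT\le2N_1$. If $J>1$, then $\gamma^2\ge e^{-66T/N}$. So in every case
\[
\bar\Delta\ge\tfrac18N^2e^{-66JT/N}\ge\tfrac18e^{-7}N^2\sqrt\rho\ge2\rho\Gamma,
\]
provided that $\rho_0$ is small enough. We first show that $JT$ queries, or $JT$ rounds in the randomized case, do not suffice to tell $\Phi_+$ from $\Phi_-$. By Lemma \ref{lem:blind}, the same argument applies to their LH versions. We label the queries, or rounds, by the pairs $(j,k)$ in lexicographic order.

\emph{Deterministic algorithms.} When query $(j,k)$ arrives, choose a unit vector $v_k\in\mathcal E_j$ orthogonal to $v_1,\dots,v_{k-1}$ and to both blocks of the queries $(j,1),\dots,(j,k)$. This is possible because $\dim\mathcal E_j\ge3T$. Answer according to $\Phi_{j,k}$, which involves only vectors that have been chosen. At the end, each query $(j,k)$ is $(j,k)$-blind. By Lemma \ref{lem:blind}, all the answers are correct for both $\Phi_+$ and $\Phi_-$.

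\emph{Randomized algorithms.} Stage by stage, draw $v_1,\dots,v_T$ uniformly among the orthonormal systems in $\mathcal E_j$. Draw the sign uniformly and independently. Fix the random bits of the algorithm, and simulate it for at most $JT$ rounds and $Q$ queries, answering round $(j,k)$ according to $\Phi_{j,k}$. The queries of that round are functions of the vectors drawn before $v_k$. Given those vectors, each $v_i$ with $i\ge k$ is uniform on the unit sphere of a subspace of $\mathcal E_j$ of dimension at least $n-3-T$.

A uniform unit vector $v\in\R^d$ satisfies $\Pr(|\ip vx|>\gamma\|x\|)\le2e^{-d\gamma^2/2}$. There are at most $Q$ rounds, each with at most $Q$ queries. So the probability that some query is not blind is at most
\[
4TQ^2\exp\left(-(n-3-T)N^{-66}/2\right)\le1/10,
\]
where we used $N^{66}\le\vartheta^{33}$ and $m\ge\vartheta^{34}\ln Q$. When all queries are blind, the true run coincides with the simulation, which does not depend on the sign. Thus the sign is guessed with probability at most $1/2+1/10<2/3$.

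It remains to show that solving any of the three tasks reveals the sign. In each case, the data $A,c,z^0$ depend neither on the sign nor on the hidden vectors.

\emph{Task (a).} Take $D=D_\pm$, $Ax=(0,x,x)$, $c=0$ and $z^0=(t_0,0)$. Let $p:=\beta t_0/\vartheta\in(0,1/3)$ and $a:=\bar\Delta/t_0\ge2\rho$. By \eqref{hom} and \eqref{start},
\[
\ip{\pi^0}{(t,z,\tau)}=p\,t/t_0+(1-p)\tau.
\]
For $D_+$, the point $\bar u:=(0,\bar z_J,1+a)\in L$ satisfies $\bar u-au^0\in K$ by \eqref{gap}. Lemma \ref{lem:omega} gives $\omega\ge a/(1+a)\ge\rho$. For $D_-$, let $u=(t,z,\tau)$ be optimal in \eqref{omega}. Then $z\in\mathcal L$ and $t=-\omega t_0$. So $(1-p)\tau=1+p\omega$, which forces $\tau\ge1$. By \eqref{gap}, $t\ge\tau\bar\Delta$, and hence $\omega\le-a\le-\rho$.

\emph{Task (b).} Take $D=D_\pm-(t_0,0)$, $A(t,x)=(t,x,x)$ and $c=(2\beta,0)$. Then $A^\top y^0=-c$ by \eqref{start}. By \eqref{gap}, the optimal value is at most $-2\beta t_0-2\beta\bar\Delta$ for $D_+$ and at least $-2\beta t_0+2\beta\bar\Delta$ for $D_-$. Finally, $2\beta\bar\Delta\ge\frac43\rho\vartheta>\epsilon$.

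\emph{Task (c).} Run the construction with $\vartheta/800$ in place of $\vartheta$. Then (F4) gives $\vartheta$-LH barriers for cones $K_\pm$. With $u^0=(t_0,0,1)$, take $D=K_\pm-u^0$, $A(x,\sigma)=(0,x,x,\sigma)$ and the objective $-\vartheta\sigma$. For $K_+$, let $h$ satisfy $Ah=(0,\bar z_J,1)/\vartheta$. Then $Ah\in\inte K_+$ by \eqref{gap}, $\ip ch=-1$, and $-\ip{y^0}{Ah}=1-p\le1$. So this instance is strictly unbounded, and $t_d\le2$ by \eqref{td}.

A solution of the task has $\sigma\ge1/\rho$. Half of it is a strictly feasible point with $\sigma\ge1/(2\rho)$, and one more query verifies this. For $K_-$ no such point exists, since \eqref{gap} forces $1+\sigma\le t_0/\bar\Delta\le1/(2\rho)$. So solving the task and making one more query reveals the sign. The additional query is absorbed in $c_0$.
\end{proof}

\begin{remark}
The measure $\omega$ in task (a) is the measure \eqref{omega} of the cone generated by $D_\pm\times\{1\}$. Since Lemma \ref{lem:blind} covers the LH barriers, the proof also shows that Lemma \ref{lem:alg} is optimal for homogeneous conic systems. Logarithmic homogeneity therefore does not lower the worst-case complexity.
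\end{remark}

\section{Stopping criteria and conclusion}
Theorem \ref{thm:upper}(a) gives a stopping rule that needs no assumption on the instance. For a tolerance $\epsilon$, run the method of Lemma \ref{lem:alg} until one of the following occurs.
\begin{enumerate}
\item If $\alpha\ge0$, return the strictly feasible point given by $u+\alpha u^0$.
\item If $b\le0$, return the exact certificate of infeasibility given by $\pi$.
\item Otherwise, if $t\ge4\nu/\epsilon$, report that $|\omega|\le\epsilon$.
\end{enumerate}
By Theorem \ref{thm:lower}(a), no algorithm improves on this rule by more than a constant factor in the worst case, once the dimension is at least of order $\sqrt\vartheta\ln\vartheta$. In the same range, Theorem \ref{thm:lower}(b) gives the lower bound $\Omega(\sqrt\vartheta\ln(\vartheta/\epsilon))$. This matches the classical path-following bound \cite{NN}, which is also the bound of \cite{KT}-Theorem 5.2 at $\sigma_f=1$. Theorem \ref{thm:lower}(c) matches the term $\sqrt\vartheta\ln(t_d/(\vartheta\epsilon))$ in Theorem \ref{thm:upper}(c) and in \cite{KT}-Proposition 7.2, for bounded $t_d$.

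Some questions are not settled here. The lower bounds concern algorithms that work for general barriers, and do not apply to a fixed explicit barrier such as the logarithmic barrier of linear programming. Some condition on the dimension is necessary, because cutting-plane methods converge at a linear rate that depends only on the dimension \cite{NY}. However, we do not know whether the factor $\ln m$ can be removed, and we have not optimized the exponent $34$. Finally, our detectors do not separate the different statuses that can occur when $\omega=0$.

\end{document}
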